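\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\Ee}{\mathscr{E}}
\newcommand{\Kk}{\mathscr{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sh}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Irr}{Irr}
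\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Simplicity for Compact Quantum Groups\\ and Their Free Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider compact matrix quantum groups $\G$ whose fusion rules satisfy a weak form of rapid decay. Examples are all quantum groups with the fusion rules of a compact Lie group, of $O_n^+$, $U_n^+$, $S_n^+$ or $H_n^{s+}$, or of the dual of a discrete quantum group with property RD. We do not assume that $\G$ is of Kac type. We prove that there is a smallest quantum subgroup $\HH$ such that $C_r(\G)$ surjects onto $C_r(\HH)$, and that $C_r(\HH)$ is always simple. Moreover, in any unital $C^*$-algebra with a free action of $\G$, every proper ideal is annihilated by an $\HH$-invariant state. Consequently $C_r(\G)$ is simple if and only if $\HH=\G$, if and only if every free action of $\G$ with simple fixed point algebra takes place on a simple algebra. In that case the powers of one explicit averaging operator converge in norm to the Haar state. The proof is an entropy argument.
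\end{abstract}

\section{Introduction}

A free action of a compact quantum group $\G$ on a $C^*$-algebra $B$ is a noncommutative principal bundle whose base is the fixed point algebra $B^\G$. Gabriel and Weber \cite{GW} studied such bundles for easy quantum groups acting on Cuntz algebras. They showed that conditions on the fusion rules carry simplicity, and more, from $B$ down to $B^\G$. This article is about the opposite direction: for which $\G$ does simplicity pass from $B^\G$ up to $B$? The first case is the translation action on the reduced algebra $C_r(\G)$, where the base is $\C$. So the question contains the $C^*$-simplicity problem for quantum groups.

For duals of discrete groups this problem goes back to Powers \cite{Pow}. A nontrivial amenable normal subgroup is an obstruction to simplicity. It is the only obstruction for linear groups (see \cite{BKKO}), but not for all finitely generated groups \cite{LB}. Simplicity of the corresponding crossed products is treated in \cite{BKKO,BK}, and the link with stationary states is due to Hartman and Kalantar \cite{HK}.

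For genuine quantum groups, simplicity has been proved one family at a time. This was done for $U_F^+$ by Banica \cite{Ban}, for $O_F^+$ under a restriction on $F$ by Vaes and Vergnioux \cite{VV}, for $S_n^+$ with $n\geq8$ by Brannan \cite{Bra}, and for $H_n^{s+}$ with $n\geq 8$ by Lemeux \cite{Lem}. The proofs use paradoxical decompositions or explicit estimates on intertwiners. A general theory of boundaries was developed in \cite{KKSV,ASK,ASV}. It provides a substitute for the amenable radical, and sufficient conditions for simplicity in terms of boundary actions. We show that, under a mild condition on the fusion rules alone, the radical is the \emph{only} obstruction.

Call a quantum subgroup $\K\subset\G$ \emph{tempered} if restriction of functions extends to a morphism $C_r(\G)\to C_r(\K)$. For the dual of a discrete group $\Gamma$, these are the duals of the quotients of $\Gamma$ by amenable normal subgroups. Call a representation $u$ \emph{admissible} if it is self-conjugate, contains the trivial representation, and has coefficients generating $C_r(\G)$. Let $R_u(n)$ be the best constant such that
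\begin{equation}\label{Eq:R}
\Big\|\sum_{w\leqslant u^{\otimes n}}f(w)\chi_w\Big\|_{C_r(\G)}\leq R_u(n)\Big(\sum_w|f(w)|^2\Big)^{1/2}
\end{equation}
for all $f$, where the sums run over irreducible classes and $\chi_w$ is the character of $w$. We say that the fusion rules of $\G$ have \emph{subexponential decay} (SD) if $R_u(n)^{1/n}\to1$.

\begin{thm}\label{Thm:A}
Let $\G$ be a compact matrix quantum group with {\rm(SD)}.
\begin{itemize}\itemsep=0pt
\item[$(a)$] There is a smallest tempered quantum subgroup $\HH\subset\G$.
\item[$(b)$] For every free action of $\G$ on a unital $C^*$-algebra $B$ and every proper closed ideal $I\subset B$, there is an $\HH$-invariant state on $B$ vanishing on $I$.
\item[$(c)$] The quotient $C_r(\HH)$ of $C_r(\G)$ is simple.
\end{itemize}
\end{thm}

Write $u=(u_{ij})$ in a basis in which the Woronowicz matrix $Q_u$ is diagonal with entries $q_j$. Put
\[
P_u(a)=\frac{1}{\Tr Q_u}\sum_{i,j}q_j\,u_{ij}^*\,a\,u_{ij},\qquad a\in C_r(\G).
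\]

\begin{thm}\label{Thm:B}
Let $\G$ be a compact matrix quantum group with {\rm(SD)}, with Haar state $h$, and let $u$ be admissible. The following are equivalent.
\begin{itemize}\itemsep=0pt
\item[$(i)$] $C_r(\G)$ is simple.
\item[$(ii)$] $\G$ has no proper tempered quantum subgroup.
\item[$(iii)$] $\|P_u^n(a)-h(a)1\|\to0$ for every $a\in C_r(\G)$.
\item[$(iv)$] Every unital $C^*$-algebra with a free action of $\G$ and no nontrivial invariant ideal is simple.
\item[$(v)$] Every unital $C^*$-algebra with a free action of $\G$ and a simple fixed point algebra is simple.
\end{itemize}
\end{thm}

Some hypothesis is necessary, because $(ii)$ does not imply $(i)$ for the duals of Le Boudec's groups \cite{LB}. Vergnioux's property RD \cite{Ver} forces $\G$ to be of Kac type. By contrast, (SD) involves only characters and is unchanged under every deformation that preserves the fusion rules. Its polynomial version is the rapid decay property for fusion algebras considered in \cite{PW}.

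The proof takes place in the infinite tensor product of copies of $B(\Hh_u)$. As in Izumi's work on Poisson boundaries \cite{Izu}, we consider the relative commutant of the intertwiners there. We show that the relative \emph{bicommutant} $\cD$ determines a tempered subgroup. A stationary state gives rise to certain operators in the tensor product. If one of them lay outside $\cD$, we could encode $m$ random signs in $O(m)$ tensor factors so that the intertwiners learn almost nothing about them, while the intertwiners of a suitable larger representation learn a fixed amount about each sign. Condition (SD) allows a gain of only $o(m)$. The scheme is modelled on the disjointness of zero-entropy systems from $K$-systems in ergodic theory, and on Nayak's bound for quantum random access codes \cite{Nay}.

Section~\ref{Sec:Rem} fixes notation. Section~\ref{Sec:SD} turns (SD) into an entropy estimate. Section~\ref{Sec:Temp} constructs the subgroup $\HH$, and Section~\ref{Sec:Stat} contains the coding argument. The two theorems are proved in Section~\ref{Sec:Proofs}, and Section~\ref{Sec:Ex} gives examples.

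\section{Reminders and review}\label{Sec:Rem}

\subsection{Compact matrix quantum groups}

We follow the conventions of \cite{NT}. Let $\G$ be a compact matrix quantum group (CMQG), with Hopf $*$-algebra $\Pol(\G)\subset C_r(\G)$ and Haar state $h$. Tensor products of $C^*$-algebras are minimal. Representations $v\in B(\Hh_v)\otimes\Pol(\G)$ are unitary and, unless stated otherwise, finite-dimensional. We write $v\otimes w=v_{13}w_{23}$ and $\End(v)=\Hom(v,v)$, and $N_{wy}^z$ is the multiplicity of $z$ in $w\otimes y$. For $x\in B(\Hh_v)$ put
\[
v(x)=(\Tr\otimes\id)\big((x\otimes1)v\big),
\]
so that $\chi_v=v(1)$. Irreducible characters are orthonormal for both $h(a^*b)$ and $h(ab^*)$. For a quantum subgroup $\K$ we denote by $\res\colon\Pol(\G)\to\Pol(\K)$ the restriction map and by $\Hom_\K$ the intertwiners of the restricted representations. The subgroup $\K$ is tempered if and only if $h_\K\circ\res$ extends to a state on $C_r(\G)$.

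The Woronowicz matrices $Q_v>0$ are natural with respect to intertwiners. They satisfy $Q_{v\otimes w}=Q_v\otimes Q_w$ and $\Tr Q_v=\Tr Q_v^{-1}=:d(v)$. Put
\[
\varphi_v=d(v)^{-1}\Tr(Q_v\,\cdot\,),\qquad\psi_v=d(v)^{-1}\Tr(Q_v^{-1}\,\cdot\,).
\]
The partial trace $\id\otimes\varphi_w$ maps $\End(v\otimes w)$ into $\End(v)$. For irreducible $z$, the orthogonality relations give
\begin{equation}\label{Eq:Orth}
h\big(z(x)z(x)^*\big)=d(z)^{-1}\|Q_z^{1/2}x\|_2^2 .
\end{equation}
Here and below, $\|\cdot\|_1$ and $\|\cdot\|_2$ of a matrix are the unnormalised Schatten norms.

Choose an orthonormal basis $(e_i)$ of $\Hh_v$ with $Q_ve_i=q_ie_i$. The KMS property of $h$ reads $h(v_{ij}a)=q_iq_jh(av_{ij})$. Together with unitarity of $v$ it yields
\begin{equation}\label{Eq:KMS}
(\varphi_v\otimes h)(v^*Yv)=(\psi_v\otimes h)(Y),\qquad Y\in B(\Hh_v)\otimes C_r(\G).
\end{equation}
Since $P_u(a)=(\varphi_u\otimes\id)(u^*(1\otimes a)u)$, we get $h\circ P_u=h$.

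The conjugate representation $\bar v$ has an orthonormal basis $(\bar e_i)$ with $Q_{\bar v}\bar e_i=q_i^{-1}\bar e_i$, such that $r=\sum_iq_i^{-1/2}\bar e_i\otimes e_i$ is invariant under $\bar v\otimes v$. For $x\in B(\Hh_v)$ define
\[
\gamma_x(T)=\langle(T\otimes x)r,r\rangle,\qquad T\in B(\Hh_{\bar v}).
\]
Every linear functional on $B(\Hh_{\bar v})$ is of this form.

\begin{lem}\label{Lem:Frob}
Let $w,z$ be irreducible and let $e_w\in\End(z\otimes\bar v)$ be the $w$-isotypic projection. Let $\iota$ run over a basis of $\Hom(z,w\otimes v)$ consisting of isometries with orthogonal ranges. Then
\[
\sum_\iota\iota^*(1\otimes x)\iota=\frac{d(z)}{d(w)}(\id\otimes\gamma_x)(e_w).
\]
\end{lem}

\begin{proof}
Write $e_w=\sum_jjj^*$ with isometries $j\in\Hom(w,z\otimes\bar v)$. By Frobenius reciprocity the maps $\iota_j=(d(z)/d(w))^{1/2}(j^*\otimes1)(1\otimes r)$ form a basis of $\Hom(z,w\otimes v)$. The operator $\iota_j^*\iota_{j'}$ is scalar, and applying $\varphi_z$ shows that it equals $\delta_{jj'}$. The formula is clear for this basis, and its left-hand side does not depend on the basis.
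\end{proof}

\subsection{Free actions}

An \emph{action} of $\G$ on a unital $C^*$-algebra $B$ is an injective unital $*$-homomorphism $\alpha\colon B\to B\otimes C_r(\G)$ such that $(\alpha\otimes\id)\alpha=(\id\otimes\Delta)\alpha$ and $\alpha(B)(1\otimes C_r(\G))$ is total. It is \emph{free} if $(B\otimes1)\alpha(B)$ is total as well \cite{Ell}. The map $E=(\id\otimes h)\alpha$ is a faithful conditional expectation onto $B^\G$. A closed ideal $I$ is \emph{invariant} if $\alpha(I)\subset I\otimes C_r(\G)$. For a tempered subgroup $\K$, a state $\omega$ is \emph{$\K$-invariant} if $(\omega\otimes\res)\alpha=\omega(\cdot)1$.

Let $\Ee$ be a finite-dimensional Hilbert space. We say that $X\in B(\Hh_v,\Ee)\otimes B$ is \emph{$v$-equivariant} if $(\id\otimes\alpha)(X)=X_{12}v_{13}$. If $\Ee=\C$ we speak of an equivariant \emph{row}. The entries of all equivariant rows span a dense subspace of $B$ \cite{Pod}. The next fact is known (see, e.g., \cite{SW}).

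\begin{lem}\label{Lem:Frame}
If the action is free, then every representation $v$ admits a $v$-equivariant isometry.
\end{lem}

\begin{proof}
For $b\in B$ and an index $i$, put $c(b,i)_j=(\id\otimes h)(\alpha(b)(1\otimes v_{ji}^*))$. This is an equivariant row, because $1\otimes v_{ji}^*=\sum_l\Delta(v_{li}^*)(v_{lj}\otimes1)$. Choose $a\in\Pol(\G)$ with $h(av_{ji}^*)=\delta_{ij}$, and approximate $1\otimes a$ by a finite sum $\sum_k(b_k\otimes1)\alpha(b_k')$. Then $\sum_kb_k\,c(b_k',i)_j$ is close to $\delta_{ij}$. So the equivariant matrix $c$ with rows $c(b_k',i)$ is left invertible, and $c(c^*c)^{-1/2}$ is an equivariant isometry.
\end{proof}

\subsection{Entropy}

Equip each finite-dimensional $C^*$-algebra with the trace that equals $1$ on minimal projections. Let $S$ and $D$ be the von Neumann entropy and the relative entropy of states, and let $\Sh$ be Shannon entropy. We use the following facts, see \cite{OP,Lin}.
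\begin{itemize}\itemsep=0pt
\item[(E1)] If $\sigma=\sum_ip_i\sigma_i$ is a convex combination of states, then
\[
0\leq S(\sigma)-\sum_ip_iS(\sigma_i)=\sum_ip_iD(\sigma_i\|\sigma)\leq\Sh(p).
\]
\item[(E2)] If $(e_i)$ is a partition of unity into projections in a full matrix algebra $\cB$, and $\cB_0=\bigoplus_ie_i\cB e_i$, then $0\leq S(\sigma|_{\cB_0})-S(\sigma)\leq\Sh\big((\sigma(e_i))_i\big)$.
\item[(E3)] $D(\sigma\|\tau)\geq\frac12\|\sigma-\tau\|^2$.
\item[(E4)] If $\tau$ is faithful and $\frac12\tau\leq\sigma\leq2\tau$, then $D(\sigma\|\tau)\leq\|\sigma-\tau\|$.
\end{itemize}
For (E4), identify states with their densities. Then $D(\sigma\|\tau)+D(\tau\|\sigma)=\Tr(\sigma-\tau)(\log\sigma-\log\tau)$, and $\|\log\sigma-\log\tau\|\leq\log2$ by operator monotonicity.

We also need a standard variant of the Powers--St\o rmer inequality.

\begin{lem}\label{Lem:PS}
Let $a_n,b_n$ be positive matrices and $x_n$ matrices with $\sup_n\|x_n\|<\infty$. If $\|x_na_n-b_nx_n\|_1\to0$, then $\|x_na_n^{1/2}-b_n^{1/2}x_n\|_2\to0$.
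\end{lem}

\begin{proof}
Passing to $2\times2$ block matrices and rescaling, we may assume that $a_n=b_n$, $x_n=x_n^*$ and $\|x_n\|\leq\frac12$. Expanding in a power series, the unitaries $y_n=x_n+i(1-x_n^2)^{1/2}$ satisfy $\|y_na_ny_n^*-a_n\|_1\to0$. The Powers--St\o rmer inequality gives $\|y_na_n^{1/2}y_n^*-a_n^{1/2}\|_2\to0$. Finally, $x_n=\frac12(y_n+y_n^*)$.
\end{proof}

\section{Fusion rules with subexponential decay}\label{Sec:SD}

Since $h$ is faithful on $C_r(\G)$, the norm in \eqref{Eq:R} is the norm of the corresponding fusion operator on $\ell^2(\Irr\G)$. So $R_u(n)$ depends only on the fusion rules. If $u'$ is another admissible representation, then $R_{u'}(n)\leq R_u(kn)$ for some $k$. Hence (SD) does not depend on $u$.

\begin{lem}\label{Lem:Sub}
Property {\rm(SD)} passes to tempered quantum subgroups.
\end{lem}

\begin{proof}
Let $\K$ be tempered and put $R=R_u(n)$. The restriction of $u$ is admissible for $\K$. For each irreducible $\K$-subrepresentation $w'$ of $u^{\otimes n}$, choose an irreducible $\G$-subrepresentation $\kappa(w')$ of $u^{\otimes n}$ containing it. The fibre of $\kappa$ over $w$ has at most $\dim\End_\K(w)=h_\K(\res(\chi_w^*\chi_w))\leq R^2$ elements.

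Fusion matrices have nonnegative entries. So it suffices to test \eqref{Eq:R} for $\K$ on functions $f\geq0$, and for those
\[
\Big\|\sum f(w')\chi_{w'}\Big\|\leq\Big\|\res\sum f(w')\chi_{\kappa(w')}\Big\|\leq\Big\|\sum f(w')\chi_{\kappa(w')}\Big\|\leq R^2\|f\|_{\ell^2}.\qedhere
\]
\end{proof}

The next proposition is the only other place where the constants $R_u(n)$ enter. The point is that the bound does not depend on $v'$.

\begin{prop}\label{Prop:Ent}
Let $v=u^{\otimes n}$ and let $v'$ be any representation. For all states $\rho$ on $B(\Hh_v)$ and $\rho'$ on $B(\Hh_{v'})$,
\[
\Big|S\big((\rho\otimes\rho')|_{\End(v\otimes v')}\big)-S\big(\rho|_{\End(v)}\big)-S\big(\rho'|_{\End(v')}\big)\Big|\leq2\log R_u(n).
\]
\end{prop}

\begin{proof}
Put $R=R_u(n)$, $\sigma=\rho\otimes\rho'$, $\cA=\End(v)\otimes\End(v')$ and $\cB=\End(v\otimes v')$. The simple summands $\cA_{w,y}$ of $\cA$ are indexed by pairs of irreducibles $w\leqslant v$, $y\leqslant v'$. Those of $\cB$ are indexed by irreducibles $z$, and the inclusion $\cA\subset\cB$ has multiplicities $N_{wy}^z$. Choose a partition of unity into minimal projections $e_i$ of $\cA'\cap\cB$, indexed by $i=(w,y,z,l)$ with $1\leq l\leq N_{wy}^z$. Multiplication by $e_i$ identifies $\cA_{w,y}$ with $e_i\cB e_i$. Put $\cB_0=\bigoplus_ie_i\cB e_i$, and regard $i$ as a random variable with law $p_i=\sigma(e_i)$.

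Apply (E1) in each summand of $\cA$ and (E2) in each summand of $\cB$. This gives
\[
0\leq S(\sigma|_{\cB_0})-S(\sigma|_\cA)\leq\Sh(i\mid w,y),\qquad
0\leq S(\sigma|_{\cB_0})-S(\sigma|_\cB)\leq\Sh(i\mid z).
\]
It remains to bound both conditional entropies by $2\log R$. For given $w,y$, the number of values of $i$ is
\[
\sum_zN_{wy}^z\leq\sum_z(N_{wy}^z)^2=\|\chi_w\chi_y\|_{L^2(\G)}^2\leq R^2.
\]
This settles the first one.

For the second, let $f(w)^2$ and $f'(y)^2$ be the masses that $\rho$ and $\rho'$ give to the isotypic projections, with $f,f'\geq0$. Then $\sqrt{p_i}\leq f(w)f'(y)$. Let $p(z)$ be the law of $z$. By the inequalities of Jensen and Cauchy--Schwarz,
\begin{align*}
\Sh(i\mid z)&\leq2\log\sum_i\sqrt{p_i\,p(z)}\leq\log\sum_z\Big(\sum_{w,y}N_{wy}^zf(w)f'(y)\Big)^2\\
&=\log\Big\|\Big(\sum_wf(w)\chi_w\Big)\Big(\sum_yf'(y)\chi_y\Big)\Big\|_{L^2(\G)}^2\leq2\log R.\qedhere
\end{align*}
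\end{proof}

\section{Obtaining a tempered subgroup}\label{Sec:Temp}

This section does not use (SD). Fix an admissible $u$. Let $(\cF,\varphi)$ be the von Neumann infinite tensor product of copies of $(B(\Hh_u),\varphi_u)$, indexed by sites $1,2,\dots$. We number the sites \emph{from right to left}. Thus $\cF_n=B(\Hh_u^{\otimes n})$ is embedded in $\cF_{n+1}$ by $x\mapsto1\otimes x$. The modular group of $\varphi$ acts on $\cF_n$ by conjugation with $Q_{u^{\otimes n}}^{it}$.

\begin{Definition}
Put $C_n=\End(u^{\otimes n})\subset\cF_n$ and
\[
\cN=\Big(\bigcup_nC_n\Big)'\cap\cF,\qquad\cD=\cN'\cap\cF .
\]
\end{Definition}

The modular group fixes each $C_n$ pointwise, so it leaves $\cN$ and $\cD$ invariant.

\begin{prop}\label{Prop:Temp}
There is a tempered quantum subgroup $\HH_u\subset\G$ such that $\cD\cap\cF_k\subset\End_{\HH_u}(u^{\otimes k})$ for all $k$.
\end{prop}

\begin{proof}
For $w\in\Irr\G$, let $\mu_n(w)$ be the value of $\varphi$ on the $w$-isotypic projection of $u^{\otimes n}$. Put
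\[
\xi_n=\sum_w\mu_n(w)^{1/2}\chi_w .
\]
The functionals $h(\xi_n\,\cdot\,\xi_n^*)$ are states on $C_r(\G)$. Let $\vartheta$ be a weak$^*$ cluster point, and let $\pi$ be its GNS representation.

Let $v=u^{\otimes k}$ and $t\in\cD\cap\cF_k$. In Steps 1--3 we show that $t\otimes1$ commutes with $(\id\otimes\pi)(v)$. By modular invariance of $\cD$ we may assume that $Q_vtQ_v^{-1}=\lambda t$ for some $\lambda>0$. Let $s\in B(\Hh_{\bar v})$ be the transpose of $t$. Checking on matrix units, we find
\[
Q_{\bar v}s=\lambda sQ_{\bar v},\qquad(1\otimes t)r=\lambda^{1/2}(s\otimes1)r,\qquad(1\otimes t^*)r=\lambda^{-1/2}(s^*\otimes1)r.
\]
Consequently
\begin{equation}\label{Eq:Gamma}
\gamma_{tx}(T)=\lambda^{-1/2}\gamma_x(sT),\qquad\gamma_{xt}(T)=\lambda^{1/2}\gamma_x(Ts).
\end{equation}
For $z\in\Irr\G$ consider the positive operators on $\Hh_z\otimes\Hh_{\bar v}$ given by
\[
g_{n,z}=\sum_w\frac{\mu_n(w)}{d(w)^2}\,e_w\in\End(z\otimes\bar v),\qquad\varrho_{n,z}=d(z)(Q_z\otimes Q_{\bar v})g_{n,z}.
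\]
The two operator factors in $\varrho_{n,z}$ commute. For fixed $n$, only finitely many $g_{n,z}$ are nonzero. We write $s$ also for $1\otimes s$.

\emph{Step 1.} Let $x\in\cF_k$ and $x'=tx-\lambda xt$. For $y\in\cN$ we have $\varphi(txy)=\lambda\varphi(xyt)=\lambda\varphi(xty)$, that is, $\varphi(x'y)=0$.

A bounded family $b=(b_z)\in\prod_zB(\Hh_z)$ defines, by decomposition into irreducibles, an operator $b_{v'}$ on each representation $v'$, and $b_{v'}$ commutes with $\End(v')$. So if the families $b^{(n)}$ have norm at most $1$, every weak cluster point of $b^{(n)}_{u^{\otimes n}\otimes v}\in\cF_{n+k}$ lies in $\cN$. By compactness,
\[
\sup_{\|b\|\leq1}\big|\varphi(x'b_{u^{\otimes n}\otimes v})\big|\longrightarrow0.
\]
Lemma~\ref{Lem:Frob} computes this expression:
\begin{align*}
\varphi(x'b_{u^{\otimes n}\otimes v})
&=\sum_{w,z}\frac{\mu_n(w)}{d(w)d(v)}\sum_\iota\Tr\big(Q_z\,\iota^*(1\otimes x')\iota\,b_z\big)\\
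&=\sum_z\frac{d(z)}{d(v)}\Tr\big(Q_z\,(\id\otimes\gamma_{x'})(g_{n,z})\,b_z\big).
\end{align*}
By \eqref{Eq:Gamma} we have $\gamma_{x'}(T)=\lambda^{-1/2}\gamma_x(sT-\lambda^2Ts)$. Letting $x$ run over a basis of $\cF_k$, we obtain
\[
\sum_zd(z)\big\|(Q_z\otimes1)(sg_{n,z}-\lambda^2g_{n,z}s)\big\|_1\longrightarrow0.
\]
Multiplying on the left by $1\otimes Q_{\bar v}$ gives $\sum_z\|s\varrho_{n,z}-\lambda\varrho_{n,z}s\|_1\to0$.

\emph{Step 2.} Apply Lemma~\ref{Lem:PS} to the direct sum over $z$. We get
\[
\sum_z\big\|s\varrho_{n,z}^{1/2}-\lambda^{1/2}\varrho_{n,z}^{1/2}s\big\|_2^2\longrightarrow0.
\]
Moving $Q_{\bar v}^{1/2}$ to the left and removing it, this becomes
\[
\sum_zd(z)\big\|(Q_z^{1/2}\otimes1)(sg_{n,z}^{1/2}-\lambda g_{n,z}^{1/2}s)\big\|_2^2\longrightarrow0.
\]
For $x''=tx-xt$, equation \eqref{Eq:Gamma} says that $\gamma_{x''}(T)=\lambda^{-1/2}\gamma_x(sT-\lambda Ts)$. Therefore
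\begin{equation}\label{Eq:L2}
\sum_zd(z)\big\|Q_z^{1/2}(\id\otimes\gamma_{x''})(g_{n,z}^{1/2})\big\|_2^2\longrightarrow0.
\end{equation}

\emph{Step 3.} Put $a=v(x'')$. Since $\chi_wa=(w\otimes v)(1\otimes x'')$, Lemma~\ref{Lem:Frob} gives
\[
\xi_na=\sum_zd(z)\,z\big((\id\otimes\gamma_{x''})(g_{n,z}^{1/2})\big).
\]
By \eqref{Eq:Orth}, the left-hand side of \eqref{Eq:L2} equals $h(\xi_naa^*\xi_n^*)$. Hence $\vartheta(aa^*)=0$ for every matrix entry $a$ of the commutator $[t\otimes1,v]$.

The same applies to $1\otimes t\in\cF_{l+k}$, which is the same element of $\cF$. The entries of $[1\otimes t\otimes1,u^{\otimes l}\otimes v]$ are the products $ca$, where $c$ is an entry of $u^{\otimes l}$. So $\vartheta(caa^*c^*)=0$. These elements $c$ span $\Pol(\G)$ as $l$ varies. Thus $\pi(a)^*$ vanishes on a dense subspace, and $\pi(a)=0$.

\emph{Step 4.} We let $\HH_u$ be the Hopf image of $\pi$ \cite{BB} and recover its Haar state as in \cite{BFS}. The spaces
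\[
\big\{T\colon\Hh_{v}\to\Hh_{v'}\ \big|\ (T\otimes1)(\id\otimes\pi)(v)=(\id\otimes\pi)(v')(T\otimes1)\big\}
\]
contain $\Hom(v,v')$ and are closed under composition, adjoints and tensor products. By Tannaka--Krein duality \cite{Wor}, they are the intertwiner spaces of a quantum subgroup $\HH_u$. We have just shown that $\cD\cap\cF_k\subset\End_{\HH_u}(u^{\otimes k})$.

Let $\vartheta'$ be the composition of $\pi$ with a faithful state on $\pi(C_r(\G))$. By faithfulness, the fixed vectors of the contraction $(\id\otimes\vartheta')(v)$ are exactly the $\HH_u$-invariant vectors, for every $v$. By the mean ergodic theorem, the Ces\`aro means of the convolution powers of $\vartheta'$ converge on $\Pol(\G)$ to $h_{\HH_u}\circ\res$. These means are states on $C_r(\G)$, so $\HH_u$ is tempered.
\end{proof}

\section{Stationary states}\label{Sec:Stat}

We keep $u$, $\cF$ and $\cD$. Let $\alpha$ be an action of $\G$ on $B$, and let $X\in B(\Hh_u,\Ee)\otimes B$ be a $u$-equivariant isometry. It defines a unital completely positive map
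\[
P_X\colon B\to B,\qquad P_X(b)=(\varphi_u\otimes\id)\big(X^*(1\otimes b)X\big).
\]
A state $\omega$ on $B$ is \emph{stationary} if $\omega\circ P_X=\omega$. The map $P_X$ preserves every ideal. So by the Markov--Kakutani theorem, every proper closed ideal is annihilated by a stationary state.

Let $X_j$ denote $X$ acting at site $j$, and put
\[
X^{(n)}=X_n\cdots X_1\in B(\Hh_u^{\otimes n},\Ee^{\otimes n})\otimes B.
\]
This is a $u^{\otimes n}$-equivariant isometry, and $P_X^n(b)=(\varphi\otimes\id)(X^{(n)*}(1\otimes b)X^{(n)})$.

\begin{thm}\label{Thm:Stiff}
Assume {\rm(SD)} and let $\omega$ be stationary. For all $k$ and all $t\in B(\Ee^{\otimes k})$, the operator
\[
\theta=(\id\otimes\omega)\big(X^{(k)*}(t\otimes1)X^{(k)}\big)\in\cF_k
\]
belongs to $\cD$, and hence to $\End_{\HH_u}(u^{\otimes k})$.
\end{thm}

\begin{proof}
We may assume that $t$ is a self-adjoint contraction. Represent $\cF$ on $L^2(\cF,\varphi)$, with cyclic vector $\Omega$, modular conjugation $J$ and modular operator $\nabla$. For self-adjoint $a\in\cF$ put
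\[
\varphi_a(x)=\langle xJaJ\Omega,\Omega\rangle,\qquad x\in B(L^2(\cF)).
\]
By Takesaki's theorem there is a $\varphi$-preserving conditional expectation $E_\cD$ onto $\cD$, and its Jones projection commutes with $J$. Put $s=\frac14(\theta-E_\cD(\theta))$. Then $\|s\|\leq\frac12$, the functional $\varphi_s$ vanishes on $\cD$, and
\[
\varphi_s(\theta)=4\varphi_s(s)=4\|\nabla^{1/4}s\Omega\|^2 .
\]
So it suffices to prove that $\varphi_s(\theta)=0$.

\emph{Step 1: choice of a block.} Let $\cF_{>M}$ be the subalgebra of $\cF$ generated by the sites $j>M$. Let $\cM_M$ be the von Neumann algebra generated by $\bigcup_nC_n$ and $J\cF_{>M}J$. These algebras decrease with $M$, and $\cM_M$ commutes with both $\cN$ and $J\cF_MJ$. Hence
\[
\bigcap_M\cM_M\subset\cN'\cap(J\cF J)'=\cD.
\]
By weak compactness of the unit ball, $\|\varphi_s|_{\cM_M}\|\to0$.

Fix $\delta>0$. Choose $M\geq k$ so large that $\|\varphi_s|_{\cM_M}\|\leq\delta$, and that the $\varphi$-preserving expectation $a$ of $s$ onto $\cF_M$ satisfies $\|(a-s)\Omega\|\leq\delta$. Then
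\begin{equation}\label{Eq:a}
\|a\|\leq\tfrac12,\qquad\varphi(a)=0,\qquad\varphi_a(\theta)=\varphi_s(\theta),\qquad\|\varphi_a|_{\cM_M}\|\leq2\delta .
\end{equation}
The functionals $\rho_{\pm1}=(\varphi\pm\varphi_a)|_{\cF_M}$ are states lying between $\frac12\varphi$ and $\frac32\varphi$. Let $n=mM$, let $\eps=(\eps_1,\dots,\eps_m)$ be independent uniform signs, and put
\[
\rho_\eps=\rho_{\eps_m}\otimes\cdots\otimes\rho_{\eps_1},
\]
a state on $\cF_n$. We write $\Ex$ for the average over the signs.

Given any family of states $(\sigma_\eps)$ on a finite-dimensional algebra, let $\sigma_{\geq j}$ be its average over $\eps_1,\dots,\eps_{j-1}$, and put $\sigma_{>j}=\sigma_{\geq j+1}$. By (E1) and telescoping, the Holevo information of the family is
\begin{equation}\label{Eq:Chain}
I(\sigma):=S(\Ex\sigma_\eps)-\Ex S(\sigma_\eps)=\sum_{j=1}^m\Ex\,D(\sigma_{\geq j}\|\sigma_{>j}).
\end{equation}

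\emph{Step 2: the intertwiners of $u^{\otimes n}$ learn little.} We claim that
\begin{equation}\label{Eq:Little}
I(\rho|_{C_n})\leq2\delta m.
\end{equation}
Fix $j$, and put $\eps'=(\eps_{j+1},\dots,\eps_m)$ and $n'=(m-j+1)M$. Then
\[
\rho_{\geq j}-\rho_{>j}=\eps_j\,\rho_{\eps'}\otimes\varphi_a\otimes\varphi,
\]
where the last factor sits on the rightmost $(j-1)M$ sites. The partial trace over these sites maps $C_n$ contractively into $C_{n'}$. By (E4), the $j$-th term of \eqref{Eq:Chain} is therefore at most
\[
\Ex\,\big\|(\rho_{\eps'}\otimes\varphi_a)|_{C_{n'}}\big\|=\Ex\,(\rho_{\eps'}\otimes\varphi_a)(c_{\eps'})
\]
for suitable contractions $c_{\eps'}\in C_{n'}$. The operators
\[
p_{\eps'}=\tfrac12(1+\eps_ma)\otimes\cdots\otimes\tfrac12(1+\eps_{j+1}a)\otimes1_{\cF_M}\in\cF_{>M}
\]
are positive and sum to $1$, and each $Jp_{\eps'}J$ commutes with $\cF$. So $x=\sum_{\eps'}c_{\eps'}Jp_{\eps'}J$ is a contraction in $\cM_M$. The last average equals $\varphi_a(x)$, which is at most $2\delta$ by \eqref{Eq:a}. This proves \eqref{Eq:Little}.

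\emph{Step 3: the stationary state reads each sign.} Let $t_j\in B(\Ee^{\otimes n})$ be $t$ placed at the sites $(j-1)M+1,\dots,(j-1)M+k$. Put
\[
T_j=X^{(n)*}(t_j\otimes1)X^{(n)}\in\cF_n\otimes B,\qquad Z=\sum_{j=1}^m\Ex\big[\eps_j(\rho_\eps\otimes\id)(T_j)\big]\in B.
\]
Each $T_j$ is a self-adjoint contraction, and $Z$ is self-adjoint. In $T_j$, the isometries $X_i$ with $i>(j-1)M+k$ cancel. Moreover $\Ex[\eps_j\rho_\eps]=\varphi\otimes\varphi_a\otimes\varphi$, with $\varphi_a$ on the $j$-th block. It follows that
\[
Z=\sum_{j=1}^mP_X^{(j-1)M}(b),\qquad b=(\varphi_a\otimes\id)\big(X^{(k)*}(t\otimes1)X^{(k)}\big).
\]
By stationarity and \eqref{Eq:a},
\begin{equation}\label{Eq:Signal}
\omega(Z)=m\,\varphi_s(\theta).
\end{equation}

\emph{Step 4: the norm of $Z$.} Let $B\subset B(\Kk_0)$ be a faithful representation. Through $\alpha$, the algebra $B$ acts faithfully on $\Kk=\Kk_0\otimes L^2(\G)$. Let $\G$ act trivially on $\Kk_0$, and on $L^2(\G)$ by the regular representation induced by $\Delta$. This gives a unitary representation $V$ on $\Kk$, which is a direct sum of finite-dimensional ones.

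Put $v=u^{\otimes n}$. Since $\Delta(v_{ij})=\sum_lv_{il}\otimes v_{lj}$, the unitary $v_{13}$ on $\Hh_v\otimes\Kk_0\otimes L^2(\G)$ intertwines $v\otimes V$ with $1\otimes V$. By equivariance of $X^{(n)}$,
\[
(\id\otimes\alpha)(T_j)=v_{13}^*(T_j)_{12}v_{13}.
\]
As $(T_j)_{12}$ commutes with $1\otimes V$, this operator is a self-intertwiner of $v\otimes V$.

Let $\zeta$ be a unit vector in a finite-dimensional subrepresentation $v'$ of $V$. Compressing $(\id\otimes\alpha)(T_j)$ gives a self-adjoint contraction $T_j'\in\End(v\otimes v')$. Let $\sigma_\eps$ be the restriction of $\rho_\eps\otimes\langle\,\cdot\,\zeta,\zeta\rangle$ to $\End(v\otimes v')$. Apply Proposition~\ref{Prop:Ent} to each $\rho_\eps$ and to $\Ex\rho_\eps$. The entropy of the state of $v'$ cancels, and \eqref{Eq:Little} gives
\[
I(\sigma)\leq2\delta m+4\log R_u(n).
\]
On the other hand, put
\[
\beta_j=\Ex\big[\eps_j\sigma_\eps(T_j')\big]=\Ex\big[\eps_j(\sigma_{\geq j}-\sigma_{>j})(T_j')\big].
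\]
By (E3) and Jensen's inequality, the $j$-th term of \eqref{Eq:Chain} is at least $\frac12\beta_j^2$. Hence
\[
\langle\alpha(Z)\zeta,\zeta\rangle^2=\Big(\sum_j\beta_j\Big)^2\leq m\sum_j\beta_j^2\leq2m\,I(\sigma).
\]
Such vectors $\zeta$ are dense in the unit sphere of $\Kk$. So $\|Z\|^2\leq4\delta m^2+8m\log R_u(mM)$.

Combining this with \eqref{Eq:Signal}, we obtain
\[
\varphi_s(\theta)^2\leq4\delta+\frac{8\log R_u(mM)}{m}.
\]
Let $m\to\infty$ and use (SD), then let $\delta\to0$. We get $\varphi_s(\theta)=0$, as required.
\end{proof}

\section{Simplicity}\label{Sec:Proofs}

Throughout this section $\G$ has (SD). We begin with $B=C_r(\G)$, $\alpha=\Delta$ and $X=u$, for which $P_X=P_u$.

\begin{prop}\label{Prop:Smallest}
Let $u$ be admissible. Every $P_u$-stationary state on $C_r(\G)$ is $\HH_u$-invariant, and $\HH_u$ is contained in every tempered quantum subgroup of $\G$.
\end{prop}

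\begin{proof}
Let $\omega$ be stationary, $v=u^{\otimes k}$, and $A=(\id\otimes\omega)(v)$. Choose a $\G$-invariant unit vector $e\in\Hh_v$. For $\xi\in\Hh_v$ put $t=\langle\,\cdot\,,\xi\rangle e$. Then $v^*(t\otimes1)v=(t\otimes1)v$, so $tA\in\End_{\HH_u}(v)$ by Theorem~\ref{Thm:Stiff}. It follows that $A^*\xi=(tA)^*e$ is $\HH_u$-invariant for every $\xi$. Equivalently,
\[
(A\otimes1)(\id\otimes\res)(v)=A\otimes1.
\]
As $k$ is arbitrary, $\omega$ is $\HH_u$-invariant.

Now let $\K$ be tempered. Choose a stationary $\omega$ vanishing on the kernel of $C_r(\G)\to C_r(\K)$. If $\xi\in\Hh_v$ is $\K$-invariant, then $A^*\xi=\xi$, so $\xi$ is $\HH_u$-invariant. By Frobenius reciprocity and Tannaka--Krein duality, $\HH_u\subset\K$.
\end{proof}

This proves Theorem~\ref{Thm:A}$(a)$. It also shows that $\HH=\HH_u$ is independent of $u$, which we use next.

\begin{proof}[Proof of Theorem~\ref{Thm:A}$(b)$]
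Take finitely many equivariant rows, for representations $v_1,\dots,v_l$. Choose an admissible representation of the form $u=1\oplus v_1\oplus\dots\oplus v_l\oplus v'$. Concatenating the given rows and padding with zeros produces a $u$-equivariant row $c$. The scalar row $c_0=(1,0,\dots,0)$ is $u$-equivariant too.

Let $Y$ be the matrix with the two rows $\delta c_0$ and $\delta c$, where $\delta>0$ is so small that $\|Y\|\leq1$. Let $W$ be a $u$-equivariant isometry, as provided by Lemma~\ref{Lem:Frame}. Then
\[
X=\begin{pmatrix}Y\\ W(1-Y^*Y)^{1/2}\end{pmatrix}
\]
is a $u$-equivariant isometry. Choose a $P_X$-stationary state $\omega$ vanishing on $I$.

Apply Theorem~\ref{Thm:Stiff} with $k=1$ and with $t$ the matrix unit $e_{12}$. Since $X^*(t\otimes1)X=\delta^2c_0^*c$, we find that $c_0^*\,\omega(c)\in\End_\HH(u)$, where $\omega(c)$ is the scalar row obtained by applying $\omega$ entrywise. Multiplying by $c_0$ shows that $\omega(c)\in\Hom_\HH(u,1)$. This says that
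\[
(\omega\otimes\res)\alpha(b)=\omega(b)1
\]
for every entry $b$ of the given rows.

Finally, take a weak$^*$ cluster point of these states along the net of finite sets of rows. It vanishes on $I$ and satisfies the last identity on a dense subspace of $B$. So it is $\HH$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
$(i)\Rightarrow(ii)$. If $\K$ is tempered, then $C_r(\G)\to C_r(\K)$ is injective by simplicity. Hence $\K=\G$.

$(ii)\Rightarrow(iii)$. We have $\HH=\G$, so $h$ is the only stationary state by Proposition~\ref{Prop:Smallest}. As $u$ contains the trivial representation, $P_u=\eta\id+(1-\eta)P'$ for some $0<\eta<1$ and some unital completely positive map $P'$. The binomial expansion shows that $\|P_u^{n+1}-P_u^n\|\to0$. So for any sequence of states $\omega_n$, every cluster point of $\omega_n\circ P_u^n$ is stationary, and hence equals $h$. For self-adjoint $a$, choose $\omega_n$ attaining the norm of $P_u^n(a)-h(a)1$. This gives $(iii)$.

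$(iii)\Rightarrow(i)$. A closed ideal containing a nonzero $a\geq0$ contains each $P_u^n(a)$, and hence $h(a)1\neq0$.

$(ii)\Rightarrow(iv)$. Suppose that $I\subset B$ is a proper closed ideal containing a nonzero $a\geq0$. By Theorem~\ref{Thm:A}$(b)$ there is a state $\omega=\omega\circ E$ vanishing on $I$. The ideal generated by $E(a)\neq0$ is invariant, so it equals $B$. Thus $\sum_lb_l^*E(a)b_l$ is invertible for finitely many $b_l\in B$.

By density we may take $b_l=c_l\xi_l$, where $c_l$ is a $v_l$-equivariant row and $\xi_l\in\Hh_{v_l}$. The states $\psi_{v_l}$ are faithful, so $\sum_l(\psi_{v_l}\otimes\id)(c_l^*E(a)c_l)$ is positive and invertible. By \eqref{Eq:KMS}, this element is $E(a')$ for
\[
a'=\sum_l(\varphi_{v_l}\otimes\id)(c_l^*ac_l)\in I.
\]
Then $0=\omega(a')=\omega(E(a'))>0$, a contradiction.

$(iv)\Rightarrow(v)$. A nonzero invariant ideal $I$ contains $E(I)\neq0$. If $B^\G$ is simple, then $1\in I$.

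$(v)\Rightarrow(i)$. The action $\Delta$ on $C_r(\G)$ is free and has fixed point algebra $\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:A}$(c)$]
The CMQG $\HH$ has (SD) by Lemma~\ref{Lem:Sub}. A tempered subgroup of $\HH$ is tempered in $\G$, so it equals $\HH$. Now apply Theorem~\ref{Thm:B} to $\HH$.
\end{proof}

\begin{cor}
Under the equivalent conditions of Theorem~{\rm\ref{Thm:B}}, $h$ is the only KMS state on $C_r(\G)$ for its modular group at its own temperature, and $L^\infty(\G)$ is a factor.
\end{cor}

\begin{proof}
Any such KMS state satisfies \eqref{Eq:KMS}. So it is stationary, and it equals $h$ by $(iii)$. An extremal KMS state is factorial.
\end{proof}

\begin{Remark}
The subgroup $\HH$ is trivial if and only if $\G$ is coamenable. A tempered subgroup of a non-coamenable quantum group is again non-coamenable. So, given (SD), $C_r(\G)$ is simple whenever $\G$ is non-coamenable and all its proper quantum subgroups are coamenable. It is also simple whenever the norm of $\chi_u$ strictly increases on passing to any proper quantum subgroup. The latter condition compares only norms of fusion graphs.
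\end{Remark}

\section{Examples}\label{Sec:Ex}

The fusion rules of the quantum reflection groups \cite{BV} belong to the following general pattern. Irreducibles are indexed by words over a finite alphabet $\Sigma$, which carries an involution and a partially defined fusion of letters, and
\begin{equation}\label{Eq:Free}
\chi_x\chi_y=\sum_{x=vz,\ y=\bar zw}(\chi_{vw}+\chi_{v\cdot w}).
\end{equation}
Here $v\cdot w$ is obtained by fusing the last letter of $v$ with the first letter of $w$, and this term is omitted when it is undefined. We call such fusion rules \emph{free}. They include those of $O_F^+$ and $U_F^+$, and those of $S_n^+$ and $H_n^{s+}$ for $n\geq4$.

\begin{prop}\label{Prop:Ex}
A CMQG has {\rm(SD)} in each of the following cases.
\begin{itemize}\itemsep=0pt
\item[$(a)$] Its fusion rules are free.
\item[$(b)$] Its fusion rules are those of a CMQG for which $\sum_{w\leqslant u^{\otimes n}}(\dim w)^2$ grows subexponentially, for instance a compact Lie group.
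\item[$(c)$] Its fusion rules are those of a CMQG whose dual has property {\rm RD}.
\end{itemize}
\end{prop}

\begin{proof}
$(a)$ Let $f$ be supported on words of length $k$, let $g$ be finitely supported, and fix $l\leq k$. By the Cauchy--Schwarz inequality, the function
\[
(v,w)\longmapsto\sum_{|z|=l}f(vz)g(\bar zw)
\]
has $\ell^2$-norm at most $\|f\|_{\ell^2}\|g\|_{\ell^2}$. On pairs with $|v|=k-l$, the map $(v,w)\mapsto vw$ is injective and the map $(v,w)\mapsto v\cdot w$ is at most $|\Sigma|^2$-to-one. Summing over $l$ in \eqref{Eq:Free} gives
\[
\Big\|\sum_xf(x)\chi_x\Big\|\leq(k+1)(1+|\Sigma|)\|f\|_{\ell^2}.
\]
Words occurring in $u^{\otimes n}$ have length $O(n)$, so $R_u(n)=O(n^{3/2})$.

$(b)$ Since $\|\chi_w\|\leq\dim w$, we have $R_u(n)^2\leq\sum_{w\leqslant u^{\otimes n}}(\dim w)^2$. For a compact Lie group, this sum is the dimension of a space spanned by monomials of degree $n$ in finitely many commuting functions. So it grows polynomially.

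$(c)$ Restrict the inequality defining property RD \cite{Ver} to linear combinations of characters.
\end{proof}

Theorems~\ref{Thm:A} and~\ref{Thm:B} therefore apply to every quantum group in this list, and in particular to all their monoidal deformations. Case $(c)$ includes the duals of finitely generated groups $\Gamma$ with rapid decay, where $\HH$ is the dual of the quotient of $\Gamma$ by its amenable radical. For the families discussed in \cite{GW} we obtain the following.

\begin{cor}
Let $\G$ be $U_n^+$ with $n\geq2$, or $O_n^+$ with $n\geq3$, or $S_n^+$ or $H_n^{s+}$ with $n\geq8$. If $\G$ acts freely on a unital $C^*$-algebra $B$ and $B^\G$ is simple, then $B$ is simple. In particular, the reduced $C^*$-algebra of every unitary Hopf--Galois object of $\G$ is simple.
\end{cor}

\begin{proof}
Property (SD) holds by Proposition~\ref{Prop:Ex}$(a)$, and $C_r(\G)$ is simple by \cite{Ban,VV,Bra,Lem}. Apply $(i)\Rightarrow(v)$ of Theorem~\ref{Thm:B}. Hopf--Galois objects are the free actions with $B^\G=\C$.
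\end{proof}

We end with a limit of the method. The operator $P_u^n$ is a sum of exponentially many conjugations, which is enough for simplicity but gives no comparison of positive elements. We do not know whether the simple algebra $C_r(\HH)$ is always purely infinite when $\HH$ is not of Kac type.

\end{document}
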